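\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}

\title{Zoll metrics without symmetries on spheres of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct metrics on $S^n$ all of whose geodesics are closed and of the same length. They are given by an explicit formula and depend on a curve of quadrics and an odd function. For every $n\geq 3$ we find among them real-analytic metrics, arbitrarily close to the round one, which have trivial isometry group, carry no non-trivial Killing tensor of any rank and are nowhere conformally flat. The construction uses the Killing 2-tensors of the sphere which correspond to Kulkarni--Nomizu squares of quadratic forms on its cone.
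\end{abstract}

\section{Introduction}
A Riemannian metric on the sphere $S^n$ is called a \emph{Zoll metric} if all its geodesics are closed and have the same least period, which we normalise to be $2\pi$. The round metric $g_0$ is the obvious example. In 1903 O.~Zoll~\cite{Z} found others among the surfaces of revolution.

In dimension two the rotational symmetry is inessential. V.~Guillemin~\cite{Gu} proved that for every odd function $f$ on $S^2$ the tensor $f g_0$ is tangent to a curve of Zoll metrics. Consequently there are Zoll metrics on $S^2$ whose only isometry is the identity (cf.~\cite[Ch.~4]{Be}). Another approach to Zoll surfaces, through twistor theory, is due to C.~LeBrun and L.~Mason~\cite{LM}.

\subsection{Zoll metrics in higher dimensions}
The linearised problem has the same answer in all dimensions. The derivative at $g_0$ of a curve of Zoll metrics integrates to zero over every great circle. By a theorem of R.~Michel~\cite{Mi}, the symmetric 2-tensors with this property are the sums of a Lie derivative of $g_0$ and a tensor which is odd under the antipodal map.

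The non-linear problem, however, is overdetermined for $n\geq 3$. The geodesics form a manifold of dimension $2n-2$, whereas the coefficients of a metric depend on only $n$ variables. In fact K.~Kiyohara~\cite{Ki1} found an obstruction of second order which shows that Guillemin's theorem is false for $n\geq 3$.

We know of two earlier constructions in these dimensions. A.~Weinstein extended Zoll's examples to metrics which are invariant under $\mathrm{O}(n)$ (cf.~\cite[Ch.~4]{Be}). These are conformally flat. Kiyohara~\cite[Part~1]{Ki2} found further Zoll metrics among the Liouville manifolds, whose geodesic flows have $n$ commuting quadratic first integrals. In both cases the geodesic equation can be solved by means of Killing tensors, and this is how the geodesics are seen to close.

To our knowledge, the following question has remained open since Guillemin's work: \emph{is there a Zoll metric on $S^n$, $n\geq3$, without symmetries?} Here a symmetry may mean an isometry, or also a hidden symmetry, i.e.\ a non-trivial Killing tensor. For minimal hypersurfaces in place of geodesics, examples without isometries were constructed by L.~Ambrozio, F.~Marques and A.~Neves~\cite{AMN}.

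\subsection{An outline of our results}
We answer the question affirmatively for both meanings at once, and even in the real-analytic category (see Theorem~\ref{th:2}).

We start from the correspondence between Killing 2-tensors and parallel algebraic curvature tensors on the metric cone, studied by K.~Heil and T.~Jentsch~\cite{HJ}. For the sphere the cone is flat, and the correspondence goes back to~\cite{McMS}. The Kulkarni--Nomizu square of a quadratic form $q$ on $\R^{n+1}$ thus defines a Killing tensor on $S^n$. Along the quadric $\{q=0\}$ this tensor has rank one.

We foliate the sphere by an arbitrary nested family of quadrics and stretch the metric in the normal direction by an amount which these Killing tensors prescribe. The geodesics of the new metric can be viewed as moving great circles, driven by the Hamiltonian flows of the Killing tensors (see Lemma~\ref{le:drift}). These flows need not commute, and in general no polynomial first integral survives. What does survive is an involution of the unit tangent bundle which reverses the orbits. It is not induced by any map of the sphere, and it forces all geodesics to close (see Theorem~\ref{th:1}).

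Two classical ideas enter the proof. The rank one property is a form of the Joachimsthal integral of the billiard in a quadric (cf.~\cite{AT}). Further, an orbit of a reversible system is periodic as soon as it meets the fixed point set of the reversing involution twice (cf.~\cite{De}).

\section{Killing tensors associated with quadrics}\label{se:quadrics}
Let $n\geq2$ and let $S^n$ be the unit sphere of the Euclidean space $V=\R^{n+1}$. We identify symmetric bilinear forms on $V$ with symmetric endomorphisms. We fix a unit vector $e_0$, put $x_0:=\langle x,e_0\rangle$ and call $\{x_0=0\}\subset S^n$ the equator.

The unit tangent bundle $\cS$ of $g_0$ consists of the orthonormal pairs $(x,v)$. It carries the contact form $\alpha_0:=\langle v,\d x\rangle$, whose Reeb field $X_0$ generates the geodesic flow. The map $\pi(x,v):=x\wedge v$ sends $\cS$ onto the Grassmannian $\cG\subset\Lambda^2V$ of oriented 2-planes, and $\d\alpha_0=\pi^*\omega$ for a real-analytic symplectic form $\omega$ on $\cG$.

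A symmetric tensor $F$ of rank $d$ on a Riemannian manifold is \emph{Killing} if $F(\dot c,\ldots,\dot c)$ is constant along every geodesic $c$. We call $F$ \emph{trivial} if it is a constant multiple of a symmetric power of the metric. For odd $d$ this means $F=0$. We will use two known facts.
\begin{enumerate}
\item[(K1)] The Killing tensors of rank $d$ on a connected open subset of $(S^n,g_0)$ are the functions $f(x\wedge v)$, where $f$ is a homogeneous polynomial of degree $d$ on $\Lambda^2V$ (cf.~\cite{Th,McMS}). For $d=2$ they are the sectional curvatures of the algebraic curvature tensors on $V$ (cf.~\cite[Theorem~1, Example~3]{HJ}).
\item[(K2)] On any Riemannian manifold, the Killing tensors of rank $d$ correspond, locally and globally, to the parallel sections of a linear connection on a direct sum of tensor bundles. The coefficients of this connection are universal polynomials in $g^{-1}$ and finitely many derivatives of $g$ (cf.~\cite{BCEG,HTY}).
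\end{enumerate}

For a symmetric bilinear form $q$ on $V$ put
\[
\Delta_q(x,v)\;:=\;q(x,x)\,q(v,v)-q(x,v)^2 .
\]
Up to a constant factor, this is the sectional curvature of the Kulkarni--Nomizu square of $q$. It depends only on $x\wedge v$ and hence is a Killing 2-tensor of $g_0$. Where $q(x,x)=0$, it reduces to $-q(x,v)^2$.

\begin{definition}\label{de:family}
Let $J:=[-2,2]$. A smooth family $(B_s)_{s\in J}$ of symmetric bilinear forms on $V$ is \emph{admissible} if $B_{-s}=B_s$ and if the forms
\[
D_s\;:=\;B_s+\tfrac s2\,\tfrac{\d}{\d s}B_s\quad(s\in J)\qquad\text{and}\qquad 4B_2-\Id
\]
are positive definite. We associate with it the quadratic forms
\[
q_s\;:=\;s^2B_s-e_0\otimes e_0 .
\]
\end{definition}

The admissible families form an open convex set in the space of even families. Since $\frac{\d}{\d s}(s^2B_s)=2sD_s$ and $B_0=D_0$, all $B_s$ are positive definite. For $x\in S^n$ the odd function $s\mapsto s\sqrt{B_s(x,x)}$ has the positive derivative $D_s(x,x)/\sqrt{B_s(x,x)}$ and exceeds $1$ at $s=2$. Hence the equation
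\begin{equation}\label{eq:u}
x_0\;=\;u(x)\sqrt{B_{u(x)}(x,x)}
\end{equation}
defines a smooth function $u\colon S^n\to(-2,2)$. It is odd and has the same sign as $x_0$. Moreover,
\begin{equation}\label{eq:level}
q_s(x,x)=0\quad\Longleftrightarrow\quad u(x)=\pm s .
\end{equation}
So the level sets of $u$ are halves of quadrics. In particular $u$ is not constant on any open set.

We define a positive even function $D$ and a vector field $N$ on $S^n$, and a function $P$ on $\cS$, by
\[
D(x):=D_{u(x)}(x,x),\qquad N:=D\grad u,\qquad P(x,v):=\langle N(x),v\rangle .
\]
Gradients and norms always refer to $g_0$. Note that $\{P\neq0\}$ is dense in $\cS$.

\begin{lemma}\label{le:K}
The Killing tensors $K_s:=-s^{-2}\Delta_{q_s}$ extend to a smooth even family on $J$. For $(x,v)\in\cS$ and $s=u(x)$ we have
\begin{equation}\label{eq:P}
q_s(x,v)\;=\;-s\,P(x,v),\qquad K_s(x\wedge v)\;=\;P(x,v)^2 .
\end{equation}
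\end{lemma}
\begin{proof}
Expanding $\Delta_{q_s}$ gives $K_s=B_s(x_0v-v_0x,\,x_0v-v_0x)-s^2\Delta_{B_s}$, which proves the first assertion.

Put $\rho:=\sqrt{B_u(x,x)}$. Differentiating~\eqref{eq:u} and multiplying by $\rho$ yields $\rho\,\d x_0-u\,B_u(x,\d x)=D\,\d u$. The vector $\rho e_0-uB_ux$ is orthogonal to $x$ by~\eqref{eq:u}, so it equals $N$. Hence $q_ux=u^2B_ux-u\rho e_0=-uN$, which is the first equation in~\eqref{eq:P}. The second follows from the first and~\eqref{eq:level} for $s\neq0$, and by continuity for $s=0$.
\end{proof}

\section{The main results}

\begin{definition}\label{de:metric}
Let $B$ be an admissible family and $\beta\colon J\to\R$ a smooth odd function. The pair $(B,\beta)$ is \emph{admissible} if the function
\[
w\;:=\;\beta(u)\,D\,|\grad u|^2
\]
satisfies $w>-1$ on $S^n$. The \emph{associated metric} is
\begin{equation}\label{eq:g}
g\;:=\;g_0+\beta(u)\,D\,(2+w)\,\d u\otimes\d u .
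\end{equation}
\end{definition}

The metric $g$ agrees with $g_0$ on the level sets of $u$. It has the same normal lines to them, and it multiplies lengths in the normal direction by $1+w$. It is smooth also at the critical points of $u$.

\begin{theorem}\label{th:1}
Let $n\geq2$. The metric associated with any admissible pair is a Zoll metric. More precisely, each of its unit speed geodesics is periodic with least period $2\pi$, and either lies in the equator or crosses it exactly twice in each period.
\end{theorem}

\begin{example}\label{ex:Weinstein}
For $B_s=\Id$ we have $u=x_0=\cos r$ and $D=1$. With $h(s):=(1-s^2)\beta(s)$ we obtain the metrics of Zoll and Weinstein,
\[
g\;=\;\big(1+h(\cos r)\big)^2\d r^2+\sin^2r\;g_{S^{n-1}} .
\]
\end{example}

\begin{example}\label{ex:constant}
Let $B$ be a constant form such that $4B-\Id$ is positive definite, and let $\beta(s)=\varepsilon s$. With $u=x_0/\sqrt{B(x,x)}$ and $\psi:=\varepsilon\,x_0\sqrt{B(x,x)}$ we see that
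\[
g\;=\;g_0+\psi\,\big(2+\psi\,|\grad u|^2\big)\,\d u\otimes\d u
\]
is a Zoll metric for all small $\varepsilon$. Its coefficients are algebraic functions.
\end{example}

\begin{remark}
If the quadrics $\{q_s=0\}$ are confocal for $s$ in the support of $\beta$, then~\eqref{eq:g} rescales one coefficient of $g_0$ in elliptic coordinates. This is the Liouville setting of~\cite{Ki2}. In Theorem~\ref{th:1} the centres, axes and shapes of the quadrics may vary independently, provided that the quadrics remain nested.
\end{remark}

\subsection{Zoll metrics without symmetries}

\begin{theorem}\label{th:2}
Let $n\geq3$. Every neighbourhood of $g_0$ in the $C^\infty$ topology contains a real-analytic Zoll metric $g$ with the following properties:
\begin{enumerate}
\item[(a)] the identity is the only isometry of $g$;
\item[(b)] every Killing tensor of $g$, of any rank and on any connected open subset of $S^n$, is trivial;
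\item[(c)] no non-empty open subset of $(S^n,g)$ is conformally flat.
\end{enumerate}
\end{theorem}

The proof shows that (b) and (c) hold for a generic real-analytic admissible pair. By (b), these metrics are not of Weinstein or Liouville type, not even locally. If $g$ is close enough to $g_0$, then it has positive curvature, and its geodesics are simple because they are $C^1$-close to great circles.

Our construction also shows that the obstruction of~\cite{Ki1} imposes no linear condition on infinitesimal deformations.

\begin{corollary}\label{co:span}
Let $n\geq 2$. The odd symmetric 2-tensors on $S^n$ which are tangent at $g_0$ to a smooth curve of Zoll metrics span a $C^\infty$-dense subspace of the space of all odd symmetric 2-tensors.
\end{corollary}

We do not claim that every Zoll metric near $g_0$ is isometric to one of the form~\eqref{eq:g}. Nor do we decide whether a metric on $S^n$ which is not conformally flat can have $2n-1$ independent polynomial integrals, as asked in~\cite[Section~3.2]{BMMT}.

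\section{The geodesic flow of the associated metric}\label{se:flow}
Let $(B,\beta)$ be admissible. The endomorphism $\Lambda y:=y+\beta(u)\,\d u(y)\,N$ of $TS^n$ is self-adjoint for $g_0$. It satisfies $\d u\circ\Lambda=(1+w)\,\d u$ and is invertible. Further, $g(y,y)=|\Lambda y|^2$. Hence $(x,v)\mapsto\Lambda^{-1}v$ identifies $\cS$ with the unit tangent bundle of $g$.

Since $g(\Lambda^{-1}v,y)=\langle v,\Lambda y\rangle$, the canonical contact form of $g$ and its differential become
\begin{equation}\label{eq:alpha}
\alpha\;=\;\alpha_0+\beta(u)\,P\,\d u,\qquad \d\alpha\;=\;\pi^*\omega+\beta(u)\,\d P\wedge\d u .
\end{equation}
The geodesic flow of $g$ is generated by the Reeb field $X$ of $\alpha$, and
\begin{equation}\label{eq:Xu}
Xu\;=\;\d u(\Lambda^{-1}v)\;=\;\frac{P}{D\,(1+w)} .
\end{equation}

Because $\beta(0)=0$, we have $\alpha=\alpha_0$ and $\d\alpha=\d\alpha_0$ at all points over the equator. So $X=X_0$ at these points. Therefore the submanifold $\{x_0=v_0=0\}$ of $\cS$ is invariant under $X$, and the orbits in it are the great circles of the equator, with least period $2\pi$. Its complement
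\[
\cS'\;:=\;\cS\setminus\{x_0=v_0=0\}
\]
is invariant as well. It is connected, since we have removed a submanifold of codimension two. The field $X$ is transversal to the hypersurface
\[
Z\;:=\;\cS'\cap\{u=0\},
\]
and $P\neq0$ on $Z$.

Let $Y_s$ be the Hamiltonian vector field of $K_s$ on $\cG$, i.e.\ $Y_s\lrcorner\,\omega=\d K_s$.

\begin{lemma}\label{le:drift}
At every point of $\cS$ we have $\displaystyle \pi_*X=\frac{\beta(u)}{2D\,(1+w)}\,Y_u$.
\end{lemma}
\begin{proof}
By continuity we may assume $P\neq0$. Let $\eta$ be the 1-form $\pi^*\d K_s$, evaluated at $s=u$ after differentiation. By~\eqref{eq:P} we have $2P\,\d P\wedge\d u=\eta\wedge\d u$. Hence $X\lrcorner\,\d\alpha=0$ reads
\[
2P\,\pi^*(\pi_*X\lrcorner\,\omega)+\beta(u)\big(\eta(X)\,\d u-(Xu)\,\eta\big)\;=\;0 .
\]
We evaluate this on $X_0$. Since $\pi_*X_0=0$ and $\d u(X_0)=P/D\neq0$, we get $\beta(u)\eta(X)=0$. The remaining terms and~\eqref{eq:Xu} give the result.
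\end{proof}

\section{Proof of Theorem~\ref{th:1}}
A great circle which meets the quadric $\{q_s=0\}$ in a point $x$ meets it in a second pair of antipodal points. We shall move $x$ to the point of this pair which lies in the opposite hemisphere.

For $(x,v)\in\cS'$ and $s=u(x)$ put
\[
\zeta\;:=\;-q_s(v,v)+2i\,q_s(x,v)\;\in\;\mathbb{C}.
\]
If $s=0$, then $\zeta=v_0^2>0$. If $s\neq0$, then $q_s$ is positive definite on $e_0^\perp$. Since the plane spanned by $x$ and $v$ meets $e_0^\perp$ in at least a line, $q_s$ is positive somewhere on this plane. As $q_s(x,x)=0$, it follows that $\zeta\neq0$.

Hence $e^{i\theta}:=\zeta/|\zeta|$ defines a smooth function $\theta\colon\cS'\to\R/2\pi\mathbb{Z}$. We define $R\colon\cS'\to\cS'$ by
\[
R(x,v)\;:=\;(x^*,v^*)\;:=\;(\cos\theta\;x+\sin\theta\;v,\;-\sin\theta\;x+\cos\theta\;v).
\]

\begin{lemma}\label{le:R}
The map $R$ is an involution which fixes $Z$ pointwise. It satisfies
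\[
u\circ R=-u,\qquad P\circ R=P,\qquad R^*\alpha=\alpha+\d\theta .
\]
\end{lemma}
\begin{proof}
On $Z$ we have $\zeta>0$, so $R$ is the identity there. Let $s=u(x)\neq0$ and $\gamma(t):=\cos t\;x+\sin t\;v$. From $q_s(x,x)=0$ we obtain
\begin{equation}\label{eq:sine}
q_s\big(\gamma(t),\gamma(t)\big)\;=\;|\zeta|\,\sin t\,\sin(\theta-t).
\end{equation}
Thus $q_s(x^*,x^*)=0$, and $u(x^*)=\pm s$ by~\eqref{eq:level}.

We determine the sign. Suppose that $\sin\theta=0$. The left hand side of~\eqref{eq:sine} is positive for some $t$, so $\cos\theta=-1$ and $x^*=-x$. Suppose that $\sin\theta\neq0$. Then $q_s(x,x^*)=\frac12|\zeta|\sin^2\theta>0$. The Cauchy--Schwarz inequality for $B_s$ gives
\[
x_0x_0^*\;<\;s^2B_s(x,x^*)\;\leq\;|x_0x_0^*| ,
\]
so $x_0x_0^*<0$. In both cases $u(x^*)=-s$.

The Killing tensor $K_s=K_{-s}$ takes the same value on $(x,v)$ and $(x^*,v^*)$, so $P^2$ is preserved by~\eqref{eq:P}. To find the sign, note that~\eqref{eq:sine} has opposite derivatives at $t=0$ and $t=\theta$. This means $q_s(x^*,v^*)=-q_s(x,v)$. By~\eqref{eq:P} the left hand side is $sP(x^*,v^*)$ and the right hand side is $sP(x,v)$. Hence $P\circ R=P$.

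Replacing $t$ by $\theta+t$ in~\eqref{eq:sine} shows that $\theta\circ R=-\theta$. So $R$ is an involution.

Finally, $\langle v^*,\d x^*\rangle=\d\theta+\cos^2\theta\,\langle v,\d x\rangle-\sin^2\theta\,\langle x,\d v\rangle=\d\theta+\alpha_0$. Since $\beta$ is odd, the form $\beta(u)P\,\d u$ is invariant under $R$. The last assertion now follows from~\eqref{eq:alpha}.
\end{proof}

In particular $R$ preserves $\d\alpha$. Therefore $R_*X=\lambda X$ for a function $\lambda$ without zeros on the connected manifold $\cS'$. On $Z$ we have $Xu\neq0$, and $u\circ R=-u$ gives $\lambda=-1$ there. Thus $\lambda<0$ everywhere, i.e.\ $R$ maps orbits of $X$ to orbits and reverses their orientation.

\begin{lemma}\label{le:closing}
An orbit of $X$ which meets $Z$ at two different times is periodic with least period $2\pi$. It meets $Z$ exactly twice in each period.
\end{lemma}
\begin{proof}
Let $c$ be the orbit. By transversality we may assume that $c(0),c(T)\in Z$ and $u\neq0$ on $c((0,T))$. The map $R$ fixes $c(0)$ and hence preserves the orbit. So we may also assume that $u>0$ on this arc.

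The curve $R\circ c|_{[0,T]}$ starts at $c(0)$, follows the orbit backwards through $\{u<0\}$ and ends at $c(T)$. Hence there is $T'>0$ such that $c(-T')=c(T)$ and $u<0$ on $c((-T',0))$. Thus $c$ is periodic with least period $T+T'$ and meets $Z$ twice in each period.

Since $\alpha(X)=1$, Lemma~\ref{le:R} gives
\[
-T'\;=\;\int_{R\circ c|_{[0,T]}}\alpha\;=\;T+\int_{c|_{[0,T]}}\d\theta .
\]
On $c((0,T))$ the map $R$ has no fixed point, so we can choose $\theta$ continuously with values in $(-2\pi,0)$. At both ends $e^{i\theta}$ tends to $1$. By~\eqref{eq:P}, $\sin\theta$ has the sign of $-uP$. By~\eqref{eq:Xu}, $P>0$ at $c(0)$ and $P<0$ at $c(T)$. Therefore $\theta$ tends to $0$ at the beginning of the arc and to $-2\pi$ at its end. We conclude that $T+T'=2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
The orbits outside $\cS'$ were described in Section~\ref{se:flow}. It remains to show that Lemma~\ref{le:closing} applies to every orbit in $\cS'$.

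For $\varepsilon\in[0,1]$ the pair $(B,\varepsilon\beta)$ is admissible. Let $X_\varepsilon$ be the corresponding Reeb field. Let $\Omega$ be the set of all $(\varepsilon,z)\in[0,1]\times\cS'$ such that the $X_\varepsilon$-orbit of $z$ meets $Z$ at two different times. This set contains $\{0\}\times\cS'$, and it is open by transversality.

Let $(\varepsilon,z)\in[0,1]\times\cS'$ be a limit of points of $\Omega$. By Lemma~\ref{le:closing}, the orbits of these points are $2\pi$-periodic and meet $\{u=0\}$ at some time in $[0,2\pi]$. Both properties pass to the limit. The $X_\varepsilon$-orbit of $z$ stays in $\cS'$, so it meets $Z$ at some times $t$ and $t+2\pi$. Thus $\Omega$ is closed. Since $[0,1]\times\cS'$ is connected, it equals $\Omega$.
\end{proof}

\section{Proof of Theorem~\ref{th:2}}
In this section $n\geq3$. We first construct a smooth example with trivial isometry group and no non-trivial global Killing tensor. Then we give an example which is not conformally flat. Finally we pass to generic analytic pairs.

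\subsection{Layers with different axes}\label{se:layers}
Let $m:=\frac12(n+1)(n+2)$ and fix numbers $0<s_1<t_1<\dots<s_m<t_m<1$. Fix even cut-off functions $\chi_j$ on $J$ with disjoint supports not containing $0$, such that $\chi_j=1$ near $[s_j,t_j]$.

Every neighbourhood of $e_0$ contains unit vectors $a_1,\ldots,a_m$ such that the $a_j\otimes a_j$ span $\mathrm{Sym}^2V$, because no non-zero quadratic form vanishes on an open subset of $S^n$. Let $a(s)$ be the unit vector in the direction of $e_0+\sum_j\chi_j(s)(a_j-e_0)$ and put
\[
B_s\;:=\;\Id+s^{-2}\big(e_0\otimes e_0-a(s)\otimes a(s)\big).
\]
As the $a_j$ tend to $e_0$, this family tends to $\Id$ in the $C^\infty$ topology. So we may assume that it is admissible. We have $q_s=s^2\,\Id-a(s)\otimes a(s)$. For $a_j$ close to $e_0$ it follows that
\[
\{u=s\}=\{x\in S^n\mid\langle a(s),x\rangle=s\},\qquad N=a(u)-u\,x .
\]
Thus $u$ takes values in $[-1,1]$, its only critical points are one maximum and one minimum, and its other level sets are round spheres.

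Let $\beta$ be a small odd function which is positive on the intervals $(s_j,t_j)$ and zero elsewhere on $[0,2]$. The associated metric $g$ can be made arbitrarily close to $g_0$. It differs from $g_0$ only on the \emph{layers} $L_j:=\{s_j<u<t_j\}$ and on their antipodal images $-L_j$. On the connected open sets
\[
U_0:=\{|u|<s_1\},\qquad U_j:=\{t_j<u<s_{j+1}\}\quad(0<j<m),\qquad U_m:=\{u>t_m\}
\]
it is round. Near the closure of $L_j$ we have $u=\langle a_j,x\rangle$ and $D=1$, and $g$ is the metric of Example~\ref{ex:Weinstein} with axis $a_j$. Further, for $s$ near $[s_j,t_j]$,
\begin{equation}\label{eq:k}
K_s\;=\;k_j-s^2,\qquad\text{where}\quad k_j(x\wedge v):=\langle a_j,x\rangle^2+\langle a_j,v\rangle^2 .
\end{equation}

\begin{proposition}\label{p:isometry}
The identity is the only isometry of $g$.
\end{proposition}
\begin{proof}
On $\pm L_j$ the sectional curvature of a plane tangent to a level set of $u$ is
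\[
1+\frac{u^2}{1-u^2}\Big(1-\frac1{(1+w)^2}\Big)\;\neq\;1 .
\]
So the $2m$ layers are exactly the components of the set where $g$ does not have constant curvature one. They form a chain, separated by the round regions. An isometry $\varphi$ either preserves each layer or reverses the chain. The volume element of $g$ is $1+w$ times that of $g_0$, so $L_1$ has larger volume than $-L_1$. Hence $\varphi$ preserves each layer and each $U_j$.

On $U_0$ the map $\varphi$ coincides with some $A\in\mathrm{O}(n+1)$. Suppose that $\varphi=A$ on $U_{j-1}$. Then $A$ preserves the sphere $\{\langle a_j,x\rangle=s_j\}$, and therefore $Aa_j=a_j$. So $A$ is an isometry of $g$ on a connected neighbourhood of the closure of $L_j$. On this neighbourhood it coincides with $\varphi$, since the two isometries agree on an open subset. As $\varphi|_{U_j}$ is the restriction of an orthogonal map, $\varphi=A$ on $U_j$.

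By induction $A$ fixes all $a_j$. These vectors span $V$, so $A=\Id$. Hence $\varphi$ is the identity.
\end{proof}

\begin{proposition}\label{p:Killing}
Every Killing tensor of $(S^n,g)$ is trivial.
\end{proposition}
\begin{proof}
We view the Killing tensor as a function $F$ on $\cS$ with $XF=0$. By (K1) there are polynomial functions $f_j$ on $\cG$ such that $F=f_j\circ\pi$ over the closure of $U_j$. Let $H_j$ be the Hamiltonian vector field of $k_j$ and $\psi^j_t$ its flow. We claim that
\begin{equation}\label{eq:claim}
H_jf_{j-1}=0\quad\text{and}\quad f_j=f_{j-1}\qquad(1\leq j\leq m).
\end{equation}
By Lemma~\ref{le:drift} and~\eqref{eq:k}, over the closure of $L_j$ we have
\[
\pi_*X\;=\;\frac{\beta(u)}{2(1+w)}\,H_j .
\]
In particular $k_j=u^2+P^2$ is constant along an orbit as long as it stays there.

Let $\sigma\in\cG$ be such that $\kappa:=k_j(\sigma)$ lies in $(s_j^2,t_j^2)$. The fibre $\pi^{-1}(\sigma)$ contains a point with $u=s_j$ and $P>0$. The orbit of this point enters $L_j$ and satisfies $u\leq\sqrt\kappa<t_j$ while it is in $L_j$. By Theorem~\ref{th:1} it reaches the equator within time $2\pi$. So it leaves $L_j$ through $\{u=s_j\}$ within this time. At that moment it lies over $\psi^j_\tau(\sigma)$, where
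\[
0\;<\;\tau\;\leq\;\pi\max\{\beta(s)\mid s_j\leq s\leq\sqrt\kappa\}.
\]
Thus $f_{j-1}(\psi^j_\tau\sigma)=f_{j-1}(\sigma)$, and Rolle's theorem yields
\[
|H_jf_{j-1}(\sigma)|\;\leq\;\tau\,\max_\cG|H_jH_jf_{j-1}| .
\]
Now $\beta$ vanishes to infinite order at $s_j$. Further, $s_j^2$ is a regular value of $k_j$, whose only critical values are $0$ and $1$. Hence the real-analytic function $H_jf_{j-1}$ vanishes to infinite order along $\{k_j=s_j^2\}$. Since $\cG$ is connected, it vanishes identically.

Next let $k_j(\sigma)>t_j^2$. The fibre $\pi^{-1}(\sigma)$ contains a point with $u=t_j$ and $P>0$. We follow its orbit backwards. Then $P$ stays bounded away from zero in $L_j$, so by~\eqref{eq:Xu} the orbit reaches $\{u=s_j\}$. It does so over a point of the form $\psi^j_{-\tau}(\sigma)$. Thus $f_j(\sigma)=f_{j-1}(\psi^j_{-\tau}\sigma)=f_{j-1}(\sigma)$ on a non-empty open subset of $\cG$. This proves~\eqref{eq:claim}.

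It follows that $H_jf_0=0$ for all $j$. If $\Pi_\sigma$ denotes the orthogonal projection onto $\sigma$, then $k_j(\sigma)=\langle\Pi_\sigma a_j,a_j\rangle$. The map $\sigma\mapsto\Pi_\sigma$ is an immersion and the $a_j\otimes a_j$ span $\mathrm{Sym}^2V$. So the $\d k_j$ span every cotangent space of $\cG$, and the $H_j$ span every tangent space. Therefore $f_0$ is constant. Every geodesic meets $U_0$ by Theorem~\ref{th:1}. We conclude that $F$ is constant on $\cS$, i.e.\ the Killing tensor is trivial.
\end{proof}

\subsection{The Cotton tensor}
Let $S$ be the Schouten tensor of a metric. Recall that in every dimension $n\geq3$ the Cotton tensor $C(x,y,z):=\nabla_xS(y,z)-\nabla_yS(x,z)$ vanishes on conformally flat open sets.

\begin{proposition}\label{p:Cotton}
Let $B:=\mathrm{diag}(1,\ldots,1,2)$ in an orthonormal basis $e_0,\ldots,e_n$, and let $\beta(s):=\varepsilon s\,(s^2-\frac14)^2$ with small $\varepsilon\neq0$. Then the Cotton tensor of the associated metric does not vanish identically.
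\end{proposition}
\begin{proof}
The level set $\Sigma:=\{u=\frac12\}=\{2x_0=\sqrt{1+x_n^2}\}$ is regular and connected. It is invariant under the reflections $x_i\mapsto-x_i$ for $i\geq1$, and $x_0$ is not constant on it. So it is not a round hypersphere, and hence it is not totally umbilic for $g_0$.

Using the gradient lines of $u$, we write near $\Sigma$
\[
g_0=b_0^2\,\d s^2+h_s,\qquad g=b^2\,\d s^2+h_s,\qquad b=(1+w)\,b_0,
\]
where $s=u$. Let $\nu$ be the unit normal of the level sets for $g$. Their second fundamental forms for the two metrics are related by $\II=\frac1{2b}\partial_sh_s=\II_0/(1+w)$.

Put $r:=s-\frac12$. The function $w$ and all its derivatives tangent to the level sets are $O(r^2)$. By the equations of Gauss and Codazzi, the components of the curvature tensors of $g$ and $g_0$ with at most one normal entry differ by $O(r^2)$. For $y,z$ tangent to the level sets the remaining components are
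\[
\mathrm{Rm}(y,\nu,\nu,z)\;=\;-\frac1b\,\partial_s\II(y,z)+\II^2(y,z)-\frac1b\,\mathrm{Hess}^{h_s}b\,(y,z).
\]
This differs from the corresponding expression for $g_0$ by $b_0^{-1}(\partial_sw)\,\II_0(y,z)+O(r^2)$. Hence
\[
\mathrm{Ric}\;=\;(n-1)\,g+\frac{\partial_sw}{b_0}\,\big(\II_0+(\tr\II_0)\,\nu^\flat\otimes\nu^\flat\big)+O(r^2).
\]
In particular $S-\frac12g$ vanishes along $\Sigma$, and so do its covariant derivatives tangent to $\Sigma$. Therefore, on $\Sigma$,
\[
C(\nu,y,z)\;=\;\nabla_\nu S(y,z)\;=\;\frac{\partial_s^2w}{(n-2)\,b_0^2}\,\II_0(y,z)+\mu\,g(y,z)
\]
for some function $\mu$. Since $\partial_s^2w\neq0$ on $\Sigma$, this does not vanish at the non-umbilic points.
\end{proof}

\subsection{Generic analytic pairs}
Let $\cA$ be the Banach space of pairs $(B,\beta)$ of an even and an odd real power series in $s$ whose coefficients $c_k$ satisfy $\sum_k3^k|c_k|<\infty$. It contains the polynomial pairs. So it is $C^\infty$-dense in the space of smooth pairs on $J$ with these parities.

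The admissible pairs form an open subset $\cA^+\subset\cA$. This set is connected, because we can first scale $\beta$ to zero and then use the convexity of the set of admissible families. By the implicit function theorem the associated metric depends continuously on a smooth admissible pair, for the $C^\infty$ topologies. For the same reason, a segment in $\cA^+$ gives a family of metrics which is real-analytic in the parameter and the point jointly.

For $d\geq1$ let $\cO_d\subset\cA^+$ be the set of pairs whose metric has only trivial Killing tensors of rank $d$ on $S^n$. Let $\cO_0\subset\cA^+$ be the set of pairs whose metric has a Cotton tensor which does not vanish identically.

\begin{lemma}\label{le:generic}
Each $\cO_d$ with $d\geq0$ is open and dense in $\cA^+$.
\end{lemma}
\begin{proof}
Let $d\geq1$. By (K2), the Killing tensors of rank $d$ correspond to the vectors in one fibre which are fixed by parallel transport along all loops. (This use of the prolongation is standard, cf.~\cite{KM}.) If for some metric there are only trivial Killing tensors, then finitely many loops already reduce the fixed space to the dimension of the space of trivial ones. This is expressed by the non-vanishing of a minor of a matrix formed from the parallel transports along these loops. The minor depends continuously on the metric in the $C^\infty$ topology, and analytically on the parameter of a segment in $\cA^+$.

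So the condition is $C^\infty$-open. By Proposition~\ref{p:Killing} and the density of $\cA$, the set $\cO_d$ is not empty. Moreover, a compact segment in $\cA^+$ which meets $\cO_d$ has only finitely many points outside $\cO_d$. The set $\cO_0$ has the same three properties. Here we use Proposition~\ref{p:Cotton} and replace the minor by a component of the Cotton tensor at one point.

Now let $d\geq0$ and consider a ball in $\cA^+$ around a point of the closure of $\cO_d$. Each point of the ball is joined to a point of $\cO_d$ by a segment in the ball, and therefore lies in the closure of $\cO_d$. So this closure is open. Since $\cA^+$ is connected, $\cO_d$ is dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
By Baire's theorem, $\cO:=\bigcap_{d\geq0}\cO_d$ is dense in $\cA^+$. Let $g$ be associated with a pair in $\cO$. It is a real-analytic Zoll metric by Theorem~\ref{th:1}. Its Cotton tensor is analytic and not identically zero, which gives (c).

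The connection in (K2) is analytic and $S^n$ is simply connected. The holonomy algebra of an analytic connection is determined by the curvature and its derivatives at one point (cf.~\cite[Ch.~II, \S10]{KN}). So every parallel section on a connected open set extends to $S^n$, which gives (b).

Finally, let a neighbourhood of $g_0$ be given. We choose the metric of Section~\ref{se:layers} in its interior. By Proposition~\ref{p:isometry} this metric has trivial isometry group. By a theorem of D.~Ebin~\cite{Eb}, the metrics with trivial isometry group on a closed manifold form an open set in the $C^\infty$ topology. Hence the pairs in $\cA^+$ whose metric lies in the given neighbourhood and satisfies (a) contain a non-empty open set. This set meets $\cO$.
\end{proof}

\section{Proof of Corollary~\ref{co:span}}
For an admissible family $B$ and any odd $\beta$, the pair $(B,\varepsilon\beta)$ is admissible for small $|\varepsilon|$. By Theorem~\ref{th:1}, the odd tensor $2\beta(u)D\,\d u\otimes\d u$ is therefore tangent to a curve of Zoll metrics.

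Let $W$ be the closed span of all these tensors, for all choices of $e_0$, $B$ and $\beta$. It is invariant under $\mathrm{O}(n+1)$. Suppose that $W$ is a proper subspace of the space of odd tensors. Then it is annihilated by a non-zero odd distributional tensor. Convolving with a suitable smooth function on $\mathrm{O}(n+1)$, we obtain a smooth odd tensor $T\neq0$ such that
\begin{equation}\label{eq:orth}
\int_{S^n}\beta(u)\,D\;T(\grad u,\grad u)\;=\;0
\end{equation}
for all $e_0$, $B$ and $\beta$.

Write $x=x_0e_0+y$ with $y\perp e_0$. Take the constant family $B(x,x):=x_0^2+\langle Ay,y\rangle$, where $A$ is a symmetric endomorphism of $e_0^\perp$ with $4A-\Id$ positive definite. Then $u$ attains its maximum $1$ only at $e_0$. Near this point,
\[
u=1-\tfrac12\langle Ay,y\rangle+O(|y|^4),\qquad \grad u=-Ay+O(|y|^2),\qquad D=1+O(|y|^2).
\]
Let $\chi\geq0$ be a non-zero smooth function with compact support in $(1,2)$. For small $\delta>0$ put $\beta(s):=\chi\big((1-s)/\delta^2\big)$ for $s\geq0$, and extend it to an odd function. The integrand in~\eqref{eq:orth} is even, so both hemispheres contribute equally. We substitute $\delta y$ for $y$, divide by $\delta^{n+2}$ and let $\delta\to0$. This gives
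\[
\int_{e_0^\perp}\chi\big(\tfrac12\langle Ay,y\rangle\big)\,T_{e_0}(Ay,Ay)\,\d y\;=\;0 .
\]
The substitution $z=A^{1/2}y$ shows that this integral is a positive multiple of $\tr(A\,T_{e_0})$. Since $A$ ranges over an open set of symmetric endomorphisms, $T_{e_0}=0$. As $e_0$ is arbitrary, $T=0$, which is a contradiction.\qed

\end{document}
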